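# Convergence on Nonsmooth Positively Homogeneous Functions of a Quasi-Newton Method: BFGS with an Armijo–Wolfe Line Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the BFGS method when it is applied, unchanged, to a convex function that is not differentiable at its minimizer. The method is known from experiments to work well in this setting, usually with a linear rate. Proofs have been restricted to special examples and to functions that are smooth away from the minimizer.

Our analysis uses an idea developed by Auger and Hansen for evolution strategies. The invariances of the algorithm are used to normalize its state, and convergence is deduced from a drift inequality for the normalized state. For BFGS, the drift inequality comes from Euler's identity for homogeneous functions.

We prove that BFGS converges on every norm, in every dimension, from every initial point and matrix, and for all step-sizes that satisfy the Armijo and Wolfe conditions. The function values decrease at least as fast as $1/K^2$ in the number $K$ of iterations. Convergence also holds for sums of a sublinear function and a smooth convex function that are minimized at the apex of the sublinear part. This gives local convergence for linear programs in penalty form and for the lasso when the minimizer is unique. If the square of the norm has a Lipschitz gradient, the convergence is linear. For the Euclidean norm in dimension $n$, the exponent that we obtain is of order $(\ln n)/n$. We also show that the Armijo and Wolfe conditions do not imply a linear rate on all polyhedral gauges.

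To our knowledge these are the first convergence proof for BFGS on general norms, and the first linear rate on the Euclidean norm with an inexact line search in dimension $n\ge2$.

**Key words.** BFGS, nonsmooth optimization, linear convergence, positively homogeneous functions, invariance, drift condition

## 1. Introduction

Quasi-Newton methods were designed for smooth functions, whose Hessian they estimate from differences of gradients. Many objective functions, such as maxima, norms and exact penalties, have no gradient at their minimizer. Lemaréchal [8] noticed early that the BFGS method is nevertheless effective on them. Lewis and Overton [10] documented this systematically, and BFGS is now the basis of general solvers for nonsmooth problems [4].

The algorithm is as follows. Its state is a point $x_k\in\mathbb R^n$ and a positive definite matrix $B_k$. Given a gradient or subgradient $g_k\neq0$ of $f$ at $x_k$, it takes the step

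$$x_{k+1}=x_k+s_k,\qquad s_k=-\alpha_kB_k^{-1}g_k. \tag{1.1}$$

For fixed constants $0<c_1<c_2<1$, the step-size $\alpha_k>0$ is required to satisfy the Armijo and Wolfe conditions

$$f(x_{k+1})\le f(x_k)+c_1\,g_k\cdot s_k,\qquad g_{k+1}\cdot s_k\ge c_2\,g_k\cdot s_k. \tag{1.2}$$

With $y_k=g_{k+1}-g_k$, the matrix is then updated by

$$B_{k+1}=B_k-\frac{B_ks_ks_k^TB_k}{s_k^TB_ks_k}+\frac{y_ky_k^T}{y_k\cdot s_k}. \tag{1.3}$$

Powell [13] proved convergence on smooth convex functions, and explicit rates are now available in that case [7, 14]. Much less is known without smoothness. Lewis and Overton [10] analyzed the absolute value on the real line. They also treated the Euclidean norm in the plane with an exact line search, and observed linear convergence numerically in higher dimensions. Lewis and Zhang [11] studied exact line searches on further planar examples. Guo and Lewis [6] derived from Powell's theorem the convergence, without a rate, on functions such as the Euclidean norm that are smooth away from the minimizer. Xie and Wächter [15] treated a class of piecewise linear functions that are unbounded below, on which a limited-memory variant can fail [1]. Gebken [5] obtained results for piecewise differentiable functions under assumptions on the behavior of the matrices $B_k$. Some hypothesis on $f$ is needed, because with exact line searches BFGS can fail on a convex polyhedral function [9].

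As far as we know, these works leave two basic questions open.

1. Does BFGS always converge to the minimizer of a norm such as $\|x\|_1$, or of the function $u^2+|v|$? We know of no proof even in the plane.
2. Is the convergence on the Euclidean norm linear, in every dimension and with an inexact line search?

We answer both questions affirmatively. For every norm $f$, in coordinates where $B_0=I$, we prove that

$$f(x_K)\le\frac{4\,\big(|x_0|^2+f(x_0)/c_1\big)}{c_1(1-c_2)\,K^2}$$

as soon as $K$ exceeds $n$ times a logarithmic factor. The same argument applies to a sublinear function plus a smooth convex function (Theorem 4.1). For $f(x)=|Ax|$ with $A$ invertible, we prove that

$$\limsup_{K\to\infty}\frac1K\ln\frac{f(x_K)}{f(x_0)}\le-\mathrm{CR},\qquad\text{where}\quad \mathrm{CR}\;e^{n\,\mathrm{CR}}=\frac{c_1(1-c_2)}{2}.$$

A linear rate holds more generally when $f^2$ has a Lipschitz gradient (Theorem 4.5). It does not hold for all sublinear functions. We construct a polyhedral function on the plane and admissible step-sizes for which $f(x_K)\ge f(x_0)e^{-C\sqrt K}$ (Theorem 4.6).

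The plan of the proof is taken from the analysis of the $(1+1)$ evolution strategy by Auger and Hansen [2]. They divide the distance to the optimum by the step-size, prove a drift condition for the resulting Markov chain on positively homogeneous functions, and read the convergence rate from the accumulated step-size changes. Here $B_k^{-1/2}$ replaces the step-size, and $\det B_k$ records its accumulated changes. Since the line search is arbitrary, our drift inequalities hold along every trajectory and no ergodic theory is needed.

The use of the trace and the determinant of $B_k$, combined with the inequality of arithmetic and geometric means, is due to Powell [13] and to Byrd and Nocedal [3]. Measuring the distance to the optimum in the current metric is familiar from the ellipsoid method. The new ingredient is that Euler's identity controls this distance for BFGS, however large the jumps of the gradient are.

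In Section 2 we define the normalized state and state the assumptions on $f$. In Section 3 we prove the drift inequalities. In Section 4 we derive the convergence results and the counterexample. Section 5 discusses what remains open.

**Notations.** We write $|x|$ for the Euclidean norm, $x\cdot y$ for the scalar product and $\partial f$ for the subdifferential. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. A function $h:\mathbb R^n\to\mathbb R$ is *sublinear* if it is convex and $h(tx)=th(x)$ for all $t>0$. It is a *gauge* if in addition $h(x)>0$ for $x\ne0$. Throughout, $c=1-c_2$.

## 2. Normalized State and Objective Function Assumptions

### 2.1. BFGS Sequences

**Definition 2.1.** Let $f:\mathbb R^n\to\mathbb R$ be convex. A *BFGS sequence* for $f$ is a sequence $(x_k,g_k,B_k)_{k\ge0}$ with $B_0$ positive definite and $0\ne g_k\in\partial f(x_k)$ that satisfies (1.1)–(1.3) for some $\alpha_k>0$.

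Nothing is assumed about how the step-sizes or the subgradients are chosen. Every run of the method of [10] that does not terminate is a BFGS sequence. We set

$$D_k=g_k^TB_k^{-1}g_k,\qquad \delta_k=-g_k\cdot s_k=\alpha_kD_k,\qquad \sigma_k=y_k\cdot s_k,\qquad B_k'=B_k-\frac{g_kg_k^T}{D_k}.$$

The following facts are standard (see [3]).

**Lemma 2.2.** *Along a BFGS sequence, every $B_k$ is positive definite, and*

$$0<c_1\delta_k\le f(x_k)-f(x_{k+1}),\qquad \sigma_k\ge c\,\delta_k. \tag{2.1}$$

*The matrix $B_k'$ is positive semidefinite with kernel $\mathbb Rs_k$. Moreover*

$$B_{k+1}=B_k'+\frac{y_ky_k^T}{\sigma_k},\qquad \frac{\det B_{k+1}}{\det B_k}=\frac{\sigma_k}{\alpha_k\delta_k}\ge\frac c{\alpha_k}. \tag{2.2}$$

### 2.2. Invariances

An invertible affine change of variables $x\mapsto Ax+a$, together with $g\mapsto A^{-T}g$ and $B\mapsto A^{-T}BA^{-1}$, maps BFGS sequences to BFGS sequences. It leaves $\alpha_k$, $\delta_k$, $\sigma_k$ and the function values unchanged. We may therefore choose the coordinates freely, for instance so that $B_0=I$.

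If $f$ is sublinear, the method is also scale-invariant. For $t>0$, the sequence $(tx_k,g_k,B_k/t)$ is again a BFGS sequence for $f$, with the same step-sizes.

### 2.3. Normalized State

Fix a reference point $z$, which will usually be the minimizer, and put

$$e_k=x_k-z,\qquad \Delta_k=f(x_k)-f(z).$$

As long as $\Delta_k>0$, the scaling is removed by passing to the normalized state $(e_k/\Delta_k,\ \Delta_kB_k)$. We measure its size through

$$V_k=e_k^TB_ke_k\qquad\text{and}\qquad T_k=\Delta_k\operatorname{tr}B_k.$$

The quantity $V_k$ is the squared distance to $z$ in the metric of the algorithm. It is the analogue of $\|X_t/\sigma_t\|^2$ in [2]. The step-size splits into two scale-free factors,

$$\alpha_k=b_k\rho_k,\qquad b_k=\frac{\Delta_k}{D_k},\qquad \rho_k=\frac{\delta_k}{\Delta_k}. \tag{2.3}$$

By (2.1), $c_1\rho_k$ is a lower bound on the relative progress of iteration $k$. The drift inequalities will bound $b_k$ from above on average, and the determinant will bound $\alpha_k$ from below on average. Together they force progress.

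### 2.4. Objective Function Assumptions

**Assumption 1.** The function $f:\mathbb R^n\to\mathbb R$ is convex. On an open convex set $\Omega$ that contains $z$, it has the form

$$f(x)=f(z)+\varphi(x)+h(x-z).$$

Here $h$ is sublinear, and $\varphi$ is convex and differentiable on $\Omega$ with $\varphi(z)=0$ and $\nabla\varphi(z)=0$. For some $L\ge0$ and all $x,x'\in\Omega$,

$$|\nabla\varphi(x)-\nabla\varphi(x')|^2\le L\,\big(\nabla\varphi(x)-\nabla\varphi(x')\big)\cdot(x-x'). \tag{2.4}$$

The conditions on $\varphi$ at $z$ cost nothing, because a linear term can be moved into $h$. Inequality (2.4) holds if $\Omega=\mathbb R^n$ and $\nabla\varphi$ is $L$-Lipschitz [12, Theorem 2.1.5]. It also holds if $\varphi$ is $C^2$ with $\nabla^2\varphi\preceq LI$ on $\Omega$, as one sees by averaging the Hessian along the segment. We do not assume that $z$ minimizes $f$.

The following functions satisfy Assumption 1 with $\Omega=\mathbb R^n$:

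- every gauge, with $z=0$ and $L=0$;
- the function $u^2+|v|$, and more generally $\sqrt{x^TAx}+x^TQx$ with $A,Q$ positive semidefinite, with $z=0$;
- the penalty function $\psi(x)+\|Ax-a\|$, for any norm, any convex $\psi$ with Lipschitz gradient and any $z$ with $Az=a$.

For the linear rate we need one more hypothesis.

**Assumption 2.** Assumption 1 holds and, in some system of coordinates, there are $\mu,\Lambda>0$ such that $h(x)\ge\sqrt\mu\,|x|$ for all $x$, and $h^2/2$ has a $\Lambda$-Lipschitz gradient.

Under Assumption 2, $z$ is the unique minimizer of $f$. The condition on $h$ holds for the $\ell_p$ norms with $2\le p<\infty$, and for every gauge that is $C^2$ away from the origin. For $h(x)=|Ax|$ with $A$ invertible, it holds with $\mu=\Lambda=1$ in the coordinates $Ax$.

In Section 3, the iterates are assumed to lie in $\Omega$. Then $u_k=g_k-\nabla\varphi(x_k)$ belongs to $\partial h(e_k)$. We split $y_k=y_k^\varphi+y_k^h$ and $\sigma_k=\sigma_k^\varphi+\sigma_k^h$, where

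$$y_k^\varphi=\nabla\varphi(x_{k+1})-\nabla\varphi(x_k),\quad y_k^h=u_{k+1}-u_k,\quad \sigma_k^\varphi=y_k^\varphi\cdot s_k,\quad \sigma_k^h=y_k^h\cdot s_k.$$

Both $\sigma_k^\varphi$ and $\sigma_k^h$ are nonnegative by convexity.

## 3. Study of the Normalized State

### 3.1. Drift Condition for Positively Homogeneous Functions

The vector $y_k^h$ can have length of order one while $\sigma_k$ is arbitrarily small. The term $y_ky_k^T/\sigma_k$ in (2.2) is then arbitrarily large, and the classical bound on the trace breaks down. The next lemma shows that this term is small in the direction of $z$.

**Lemma 3.1.** *Under Assumption 1,*

$$0\le y_k^h\cdot e_{k+1}\le\min\{\sigma_k^h,\delta_k\}\qquad\text{and}\qquad 0\le-y_k^h\cdot e_k\le\sigma_k^h.$$

*Proof.* If $h$ is sublinear and $u\in\partial h(e)$, then $u\cdot e=h(e)$, which is Euler's identity, and $u\cdot w\le h(w)$ for all $w$. Hence

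$$y_k^h\cdot e_{k+1}=h(e_{k+1})-u_k\cdot e_{k+1}\ge0,\qquad -y_k^h\cdot e_k=h(e_k)-u_{k+1}\cdot e_k\ge0.$$

These two numbers add up to $\sigma_k^h$, so each is at most $\sigma_k^h$.

The first number also equals $h(e_{k+1})-h(e_k)-u_k\cdot s_k$. Adding the nonnegative quantity $\varphi(x_{k+1})-\varphi(x_k)-\nabla\varphi(x_k)\cdot s_k$ gives $f(x_{k+1})-f(x_k)+\delta_k$, which is at most $\delta_k$. ∎

**Proposition 3.2.** *Under Assumption 1, if $\Delta_k>0$, then*

$$V_{k+1}\le V_k-\Delta_kb_k+\delta_k+L|e_{k+1}|^2. \tag{3.1}$$

*Proof.* The matrix $B_k'$ annihilates $s_k=e_{k+1}-e_k$. By (2.2),

$$V_{k+1}=e_k^TB_k'e_k+\frac{(y_k\cdot e_{k+1})^2}{\sigma_k}=V_k-\frac{(g_k\cdot e_k)^2}{D_k}+\frac{(y_k\cdot e_{k+1})^2}{\sigma_k}.$$

Convexity gives $g_k\cdot e_k\ge\Delta_k>0$, so that $(g_k\cdot e_k)^2/D_k\ge\Delta_kb_k$. By Lemma 3.1 and (2.4),

$$|y_k\cdot e_{k+1}|\le\sqrt{\sigma_k^h}\sqrt{\delta_k}+\sqrt{\sigma_k^\varphi}\sqrt L\,|e_{k+1}|.$$

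The Cauchy–Schwarz inequality now yields $(y_k\cdot e_{k+1})^2\le\sigma_k(\delta_k+L|e_{k+1}|^2)$. ∎

### 3.2. Drift Condition for Gauges with a Smooth Square

Under Assumption 2, the whole normalized matrix can be controlled. Note that $\Delta_k>0$ for all $k$, since the function values decrease strictly and $z$ is the minimizer.

**Proposition 3.3.** *Under Assumption 2, in the coordinates of that assumption,*

$$T_{k+1}\le T_k-\mu b_k+M_k,\qquad M_k=\Delta_k\Big(L+\frac{2\Lambda}{h(e_k)}\Big). \tag{3.2}$$

*Proof.* The function $Q=h^2/2$ is convex with a $\Lambda$-Lipschitz gradient. By [12, Theorem 2.1.5], for all $v,w$,

$$Q(v)-Q(w)-\nabla Q(w)\cdot(v-w)\ge\frac{|\nabla Q(v)-\nabla Q(w)|^2}{2\Lambda}.$$

Take $v=e_k/h(e_k)$ and $w=e_{k+1}/h(e_{k+1})$. Then $Q(v)=Q(w)$, $\nabla Q(v)=u_k$, $\nabla Q(w)=u_{k+1}$ and $u_{k+1}\cdot w=1$. The inequality becomes

$$\frac{|y_k^h|^2}{2\Lambda}\le1-\frac{u_{k+1}\cdot e_k}{h(e_k)}=\frac{-y_k^h\cdot e_k}{h(e_k)}\le\frac{\sigma_k^h}{h(e_k)},$$

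where the last step is Lemma 3.1. Together with $|y_k^\varphi|^2\le L\sigma_k^\varphi$ and the Cauchy–Schwarz inequality, this gives $\Delta_k|y_k|^2/\sigma_k\le M_k$.

Since $\varphi\ge0$, we also have $|g_k||e_k|\ge\Delta_k\ge h(e_k)\ge\sqrt\mu\,|e_k|$, so that $|g_k|^2\ge\mu$. Taking traces in (2.2),

$$T_{k+1}\le\Delta_k\operatorname{tr}B_{k+1}=T_k-b_k|g_k|^2+\Delta_k\frac{|y_k|^2}{\sigma_k}\le T_k-\mu b_k+M_k.\qquad∎$$

### 3.3. Growth of the Determinant

Without Assumption 2 we have no useful bound on the trace. We use instead that at most $n$ of the rank-one updates contribute to any term of the determinant.

**Lemma 3.4.** *Let $B_0=I$. For every $K$ there is a set $J\subset\{0,\dots,K-1\}$ with $|J|\le n$ such that*

$$\det B_K\le(K+1)^n\prod_{j\in J}\frac{|y_j|^2}{\sigma_j}.$$

*Proof.* Let $Y$ be the $n\times K$ matrix with columns $y_j/\sqrt{\sigma_j}$. By (2.2), $B_K\preceq I+YY^T$. Hence $\det B_K\le\det(I+Y^TY)$, which is the sum of all principal minors of $Y^TY$.

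Minors of order greater than $n$ vanish. There are at most $(K+1)^n$ others. By Hadamard's inequality, the minor indexed by $J$ is at most $\prod_{j\in J}|y_j|^2/\sigma_j$. Choose $J$ to maximize this product. ∎

### 3.4. The Recursion in the Plane

The following description of the dynamics is needed only for the counterexample. Let $n=2$, let $f$ be a gauge, let $z=0$, and put $q_k=B_k'x_k$. This vector does not depend on $\alpha_k$. If $q_k\ne0$, it is orthogonal to $s_k$ and therefore determines the line that is searched.

**Lemma 3.5.** *Suppose that $q_k\neq0$. Let $\theta_k=y_k\cdot x_{k+1}/\sigma_k$ and $\nu_k=g_{k+1}\cdot s_k/\sigma_k$. Then $0\le\theta_k\le1$, $q_k\cdot x_{k+1}>0$, and*

$$q_{k+1}=q_k+\theta_ky_k-b_{k+1}g_{k+1}, \tag{3.3}$$

$$\frac{f(x_{k+1})}{b_{k+1}}=D_{k+1}=\frac{\big(f(x_{k+1})-\nu_k\theta_k\sigma_k\big)^2}{q_k\cdot x_{k+1}}+\nu_k^2\sigma_k. \tag{3.4}$$

*Proof.* The bounds on $\theta_k$ come from Lemma 3.1. Since $B_k'x_{k+1}=q_k$, we have $B_{k+1}x_{k+1}=q_k+\theta_ky_k$. Then (3.3) follows from $g_{k+1}\cdot x_{k+1}=f(x_{k+1})$.

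The matrix $B_k'$ is positive semidefinite of rank one. Hence $q_k\cdot x_{k+1}>0$ and

$$B_{k+1}=\frac{q_kq_k^T}{q_k\cdot x_{k+1}}+\frac{y_ky_k^T}{\sigma_k}.$$

The vectors $q_k,y_k$ form a basis, because $q_k\cdot s_k=0<y_k\cdot s_k$. Write $g_{k+1}=\kappa q_k+\nu y_k$. Then $D_{k+1}=\kappa^2\,q_k\cdot x_{k+1}+\nu^2\sigma_k$. Taking the scalar product of $g_{k+1}$ with $s_k$ gives $\nu=\nu_k$. Taking it with $x_{k+1}$ gives $\kappa\,q_k\cdot x_{k+1}=f(x_{k+1})-\nu_k\theta_k\sigma_k$. ∎

## 4. Convergence of BFGS with an Armijo–Wolfe Line Search

### 4.1. Global Convergence

**Theorem 4.1.** *Let $f$ satisfy Assumption 1. Consider a BFGS sequence with iterates in $\Omega$, with $B_0=I$ and $\Delta_0>0$. Let $K\ge1$ and $G\ge\max_{k\le K}|g_k|$, and put*

$$S_K=|e_0|^2+\frac{\Delta_0}{c_1}+L\sum_{k=1}^K|e_k|^2.$$

*If*

$$K\ge n\log_2\!\big(2K^4(1+G^2/S_0)\big), \tag{4.1}$$

*then*

$$f(x_K)-f(z)\le\frac{4S_K}{c_1(1-c_2)K^2}. \tag{4.2}$$

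For a given $G$, condition (4.1) holds once $K$ exceeds an absolute constant times $n\ln\big(n(2+G^2/S_0)\big)$. The dimension and the size of the subgradients enter the statement only through this threshold. The proof uses only the first $K$ iterations, so the theorem also applies to runs that terminate later.

*Proof.* Suppose that (4.2) fails. Then $\Delta_k\ge\Delta_K>0$ for all $k\le K$. For $k<K$ put

$$a_k=\Delta_kb_k,\qquad \tau_k=\frac{\delta_k}{\Delta_k^2},$$

so that $\alpha_k=a_k\tau_k$ by (2.3).

We first bound the sums of both factors. We sum (3.1) over $k<K$, and use $V_K\ge0$ and $\sum_{k<K}\delta_k\le\Delta_0/c_1$. We also note that (2.1) gives $c_1\tau_k\le1/\Delta_{k+1}-1/\Delta_k$. Therefore

$$\sum_{k<K}a_k\le S_K,\qquad \sum_{k<K}\tau_k\le\frac1{c_1\Delta_K}. \tag{4.3}$$

Next we compare the two bounds on the determinant. We have $|y_j|\le2G$ and $\sigma_j\ge c\delta_j\ge c\tau_j\Delta_K^2$. By (2.2) and Lemma 3.4,

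$$\prod_{k<K}\frac c{a_k\tau_k}\le\det B_K\le(K+1)^n\prod_{j\in J}\frac{4G^2}{c\,\tau_j\Delta_K^2}.$$

The factors $\tau_j$ with $j\in J$ cancel. Define $\tilde\tau_k=\tau_k$ for $k\notin J$ and $\tilde\tau_k=1/(c_1K\Delta_K)$ for $k\in J$. We obtain

$$c^K\le(K+1)^n\Big(\frac{4c_1G^2K}{c\,\Delta_K}\Big)^{|J|}\prod_{k<K}a_k\prod_{k<K}\tilde\tau_k.$$

By (4.1), $|J|\le n\le K$, and hence $\sum_{k<K}\tilde\tau_k\le2/(c_1\Delta_K)$. Applying the inequality of arithmetic and geometric means to both products gives

$$\Big(\frac{c_1c\,K^2\Delta_K}{2S_K}\Big)^K\le(K+1)^n\Big(\frac{4c_1G^2K}{c\,\Delta_K}\Big)^{|J|}.$$

We assumed that $\Delta_K>4S_K/(c_1cK^2)$. The left side is therefore larger than $2^K$, and

$$\frac{4c_1G^2K}{c\,\Delta_K}<\frac{c_1^2G^2K^3}{S_K}\le\frac{G^2K^3}{S_0}.$$

Hence $2^K<\big(2K^4(1+G^2/S_0)\big)^n$, which contradicts (4.1). ∎

**Corollary 4.2.** *Let $f$ satisfy Assumption 1, and consider a BFGS sequence with iterates in $\Omega$ and arbitrary $B_0$.*

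*(i) If $(x_k)$ is bounded, then $f(x_K)\le f(z)+O(1/K)$. In particular $\lim f(x_k)\le f(z)$.*

*(ii) If $z$ is the unique minimizer of $f$, then $x_k\to z$.*

*(iii) If in addition $L=0$, or $\Delta_k\ge m|e_k|^2$ for some $m>0$ and all $k$, then $f(x_K)-f(z)=O(1/K^2)$.*

*Proof.* Choose coordinates with $B_0=I$. We may assume $\Delta_0>0$. A finite convex function has bounded subgradients on bounded sets. For a bounded sequence, (4.1) thus holds for all large $K$, and $S_K=O(K)$. This proves (i).

A finite convex function with a unique minimizer has compact sublevel sets, so (ii) follows from (i).

For (iii), it suffices to show that $S_K$ is bounded. This is clear if $L=0$. Otherwise $S_K\le S_0+(L/m)\sum_{k\le K}\Delta_k$. By (i), $S_K=O(\ln K)$. Then (4.2) gives $\Delta_K=O(K^{-2}\ln K)$, which is summable. ∎

This answers the first question of the introduction. Every BFGS sequence converges to the minimizer, with $f(x_K)=O(1/K^2)$, on every gauge and on $u^2+|v|$.

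### 4.2. Local Convergence on Polyhedral and Related Functions

Consider the functions

$$f(x)=\psi(x)+P(x)+\sum_{i=1}^r|A_ix-a_i|, \tag{4.4}$$

where $\psi$ is convex and $C^2$, and $P$ is a maximum of finitely many affine functions. This class contains linear programs in exact penalty form, the lasso, the group lasso, support vector machines and the Fermat–Weber problem.

Such a function satisfies Assumption 1 on a small ball $\Omega$ around any point $z$. Indeed, near $z$ the function $P-P(z)$ is a sublinear function of $x-z$, and so are the norms that vanish at $z$. All other terms are convex and $C^2$ near $z$.

**Corollary 4.3.** *Let $f$ be of the form (4.4), with a unique minimizer $z$. There is $\varepsilon>0$ such that every BFGS sequence with $f(x_0)\le f(z)+\varepsilon$ converges to $z$, whatever the matrix $B_0$. The rates of Corollary 4.2 apply.*

*Proof.* For small $\varepsilon$, the sublevel set $\{f\le f(z)+\varepsilon\}$ lies in $\Omega$. The iterates stay in this set by (2.1). ∎

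Farther from the minimizer, the theorem restricts the points at which the method can stall. They must be stationary in every direction along which $f$ is differentiable.

**Corollary 4.4.** *Let $f$ be of the form (4.4), and let a BFGS sequence converge to $\bar x$. If the directional derivative satisfies $f'(\bar x;-d)=-f'(\bar x;d)$, then $f'(\bar x;d)=0$.*

*Proof.* Write the decomposition of Assumption 1 on a ball $\Omega$ around $\bar x$, so that $h=f'(\bar x;\cdot)$. If the claim fails, then after a change of sign $h(d)=-h(-d)<0$. Subadditivity gives $h(w)=h(w-td)+t\,h(d)$ for all $w$ and all $t>0$.

For small $t$, the point $z=\bar x+td$ therefore lies in $\Omega$, satisfies $f(z)<f(\bar x)$, and is also a valid reference point in Assumption 1. Corollary 4.2(i), applied to a tail of the sequence, gives $f(\bar x)\le f(z)$. This is a contradiction. ∎

### 4.3. Linear Convergence

**Theorem 4.5.** *Let $f$ satisfy Assumption 2, and let $\mathrm{CR}>0$ be the solution of*

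$$\mathrm{CR}\;e^{n\,\mathrm{CR}}=\frac{c_1(1-c_2)\,\mu}{2\Lambda}. \tag{4.5}$$

*Then every BFGS sequence with iterates in $\Omega$ satisfies*

$$\limsup_{K\to\infty}\frac1K\ln\frac{f(x_K)-f(z)}{f(x_0)-f(z)}\le-\mathrm{CR}\qquad\text{and}\qquad\limsup_{K\to\infty}\frac1K\ln|x_K-z|\le-\mathrm{CR}.$$

*Proof.* We work in the coordinates of Assumption 2. By Corollary 4.2, $e_k\to0$. Since $0\le\varphi(x_k)\le L|e_k|^2/2$ and $h(e_k)\ge\sqrt\mu\,|e_k|$, we have $\Delta_k/h(e_k)\to1$. Hence $M_k\to2\Lambda$.

Put $\Theta_K=T_0+\sum_{k<K}M_k$, so that $\Theta_K/K\to2\Lambda$. Summing (3.2) gives

$$T_K+\mu\sum_{k<K}b_k\le\Theta_K.$$

Let $\lambda_K=K^{-1}\ln(\Delta_0/\Delta_K)>0$. By (2.1), $c_1\rho_k\le1-\Delta_{k+1}/\Delta_k\le\ln(\Delta_k/\Delta_{k+1})$. Hence $\sum_{k<K}\rho_k\le K\lambda_K/c_1$. From (2.2), (2.3) and the inequality of arithmetic and geometric means,

$$\det B_K\ge\det B_0\prod_{k<K}\frac c{b_k\rho_k}\ge\det B_0\Big(\frac{c_1c\,\mu K}{\Theta_K\lambda_K}\Big)^K.$$

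On the other hand,

$$\det B_K\le\Big(\frac{T_K}{n\Delta_K}\Big)^n\le\Big(\frac{\Theta_K}{n\Delta_0}\Big)^ne^{nK\lambda_K}.$$

Comparing the two bounds and taking $K$-th roots, we find

$$\lambda_Ke^{n\lambda_K}\ge\frac{c_1c\,\mu K}{\Theta_K}\left[\det B_0\Big(\frac{n\Delta_0}{\Theta_K}\Big)^n\right]^{1/K}.$$

The right side converges to $c_1c\mu/(2\Lambda)$. Since $\lambda\mapsto\lambda e^{n\lambda}$ is increasing on $(0,\infty)$, we get $\liminf\lambda_K\ge\mathrm{CR}$. The statement on $x_K$ follows from $\sqrt\mu\,|e_K|\le\Delta_K$. ∎

For $f(x)=|Ax|$ with $A$ invertible we can take $\mu=\Lambda=1$, which answers the second question of the introduction. The exponent does not depend on $A$, $x_0$ or $B_0$. For fixed $c_1$ and $c_2$, (4.5) gives $\mathrm{CR}\sim(\ln n)/n$ as $n\to\infty$.

### 4.4. Failure of Linear Convergence on a Polyhedral Gauge

Theorem 4.5 does not extend to all gauges. In the following example the normalized state escapes to infinity. The iterates travel back and forth between two ridges, and they spend more time at a ridge on each visit.

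**Theorem 4.6.** *Let $\gamma_1,\gamma_2,\gamma_3$ span $\mathbb R^2$ and satisfy $\gamma_1+\gamma_2+\gamma_3=0$. Let $f(x)=\max_i\gamma_i\cdot x$, and let $c_1\le1/4$. There exist a constant $C$ and a BFGS sequence for $f$, with $f$ differentiable at every iterate, such that*

$$f(x_K)\ge f(x_0)\,e^{-C\sqrt K}\qquad\text{for all }K.$$

*Proof.* Write $\ell_i=\gamma_i\cdot x$, so that $\ell_1+\ell_2+\ell_3=0$. We call an iterate a *launch* of size $A>0$ and value $F>0$ on side $i\in\{2,3\}$ if

$$f(x_k)=\ell_i=F,\qquad 0<\ell_i-\ell_1\le F/100,\qquad q_k=A\big(\gamma_1-\tfrac12\gamma_i\big).$$

We show that there is an absolute constant $A_0\ge1$ with the following property. From a launch of size $A\ge A_0$, one can reach by admissible steps a launch on the other side with size at least $1.4A$ and value at least $F/5$, using at least $\frac12\log_{10}A$ steps. By symmetry we take $i=2$. All constants in $O(\cdot)$ are absolute.

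*The long step.* The step is orthogonal to $q_k$ and decreases $\ell_2$. It therefore changes $(\ell_1,\ell_2,\ell_3)$ by $(-t/2,\,-t,\,3t/2)$ for some $t>0$, and $\delta_k=t$. We choose $t$ so that $\ell_3-\ell_1=F/100$ at the new point.

If $w\in(0,F/100]$ is the initial value of $\ell_2-\ell_1$, this gives $t=1.505F-w$. The new function value is $\ell_3=0.2575F-w/2\in[0.25F,\,0.26F]$. The decrease exceeds $t/4$, so the Armijo condition holds. The Wolfe condition holds because $\gamma_3\cdot s_k>0$.

For this step, $\sigma_k=5t/2$ and $\nu_k=3/5$, so (3.4) gives $b_{k+1}\le1$. Moreover $q_k=\frac32A\gamma_1+\frac12A\gamma_3$ and $y_k=\gamma_1+2\gamma_3$. By (3.3), the new vector $q$ has the form

$$q=A_1\gamma_1+A_3\gamma_3,\qquad A_1=\tfrac32A+O(1),\qquad A_3=\tfrac12A+O(1). \tag{4.6}$$

*Crossing steps.* Suppose that $q=A_1\gamma_1+A_3\gamma_3$, with $A_1,A_3>0$ and $A_3/(A_1+A_3)\in[\frac15,\frac45]$. Suppose also that $f=\max\{\ell_1,\ell_3\}\le F$, and that the *gap* $w=|\ell_1-\ell_3|$ is positive.

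Along the search direction, the larger of $\ell_1,\ell_3$ decreases and the smaller increases. They do so in proportions $r$ and $1-r$ for some $r\in[\frac15,\frac45]$. We step across the ridge $\ell_1=\ell_3$, to a point with any chosen gap $w'\in(0,w/10]$. Provided $\ell_2$ remains negative, which is checked below, this step has

$$\sigma=w+w',\qquad \delta=r\sigma,\qquad \nu=1-r\ge\tfrac15.$$

The function value decreases by $rw-(1-r)w'$, which lies between $0.6\,rw$ and $w$. Since $\delta\le1.1\,rw$, the Armijo condition holds. The Wolfe condition holds because $\nu>0$. By (3.4), the next value of $b$ is at most $25F/w$. By (3.3), each of $A_1$ and $A_3$ changes by at most

$$1+25F/w. \tag{4.7}$$

*The stay at the ridge.* Let $N$ be the smallest even integer with $N\ge\frac12\log_{10}A$, and let $w_m=10^{-m}F/100$. After the long step we make $N$ crossing steps, with successive gaps $w_0,w_1,\dots,w_N$. As $N$ is even, we end on the side where $\ell_3>\ell_1$. We then choose $\omega\in(0,w_N/10]$ and make two more crossing steps, to the gaps $\omega$ and $\omega/10$.

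Since $10^N\le100\sqrt A$, the bounds (4.7) for the first $N+1$ crossing steps add up to $O(\sqrt A)$. In view of (4.6), each of the $N+2$ crossing steps starts with

$$A_1=\tfrac32A+O(\sqrt A),\qquad A_3=\tfrac12A+O(\sqrt A).$$

For $A_0$ large enough, the required bounds on $A_3/(A_1+A_3)$ therefore hold throughout.

The total decrease of $f$ during the crossing steps is at most $\sum_mw_m=F/90$. Hence $f\ge F/5$, both $\ell_1$ and $\ell_3$ stay positive, and $\ell_2$ stays negative.

*The choice of $\omega$.* Let $A_1,A_3$ be the coefficients at the start of the last crossing step. That step has $y=\gamma_3-\gamma_1$ and ends at a point with gradient $\gamma_3$. By (3.3), the new coefficients are

$$A_1'=A_1-\theta,\qquad A_3'=A_3+\theta-b.$$

They depend continuously on $\omega$, and $A_1'=\frac32A+O(\sqrt A)$ for every $\omega$. For $\omega=w_N/10$, (4.7) shows that $A_3'=\frac12A+O(\sqrt A)>0$.

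Now let $\omega\to0$. For the last step we have $\sigma=1.1\,\omega$. At its end point, $q\cdot x=(A_1+A_3)f-A_1\omega/10$ and $f\ge F/5$. Then (3.4) shows that $b-(A_1+A_3)\to0$, that is, $A_3'/A_1'\to-1$.

By the intermediate value theorem, some $\omega$ gives $A_3'=-A_1'/2$. The final gap $\omega/10$ is at most $10^{-4}F\le f/100$. The final iterate is thus a launch on side 3. Its value is at least $F/5$, and its size $A_1'$ is at least $1.4A$ if $A_0$ is large enough.

*Conclusion.* Let $x_0$ have $\ell_2=1$ and $\ell_1=0.99$. Put $q=A_0(\gamma_1-\frac12\gamma_2)$, so that $q\cdot x_0>0$, and let

$$B_0=\frac{qq^T}{q\cdot x_0}+\gamma_2\gamma_2^T.$$

Then $D_0=1$ and $q_0=q$, so $x_0$ is a launch of size $A_0$.

We repeat the construction indefinitely. The $j$-th launch has value at least $5^{-j}f(x_0)$. It occurs after at least $\sum_{i<j}\frac12\log_{10}(1.4^iA_0)\ge j(j-1)/15$ iterations. The function values decrease along the sequence, so the claim follows. ∎

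## 5. Discussion

We have proved that BFGS with an Armijo–Wolfe line search converges on every gauge. It also converges when a smooth convex term is added, provided that the apex of the sublinear part is the unique minimizer. The convergence is linear under Assumption 2. The algorithm is not modified, and nothing is assumed about the matrices that it generates.

As in [2], the convergence rate is governed by the stability of the normalized state. Under Assumption 2, the normalized matrix satisfies the scale-free drift inequality (3.2), and the rate is linear. For a general gauge, (3.1) bounds $V_k$ but not the scale-free ratio $V_k/\Delta_k$. In the example of Theorem 4.6, this ratio is at least $q_k\cdot x_k/f(x_k)\ge0.49A$ at a launch of size $A$. It is therefore unbounded, and the linear rate is lost.

Several questions remain open. For general gauges, we do not know the worst-case rate, which lies between $K^{-2}$ and $e^{-C\sqrt K}$. The step-sizes in Theorem 4.6 are chosen deliberately, and they are only required to satisfy the weak Wolfe condition in (1.2). The example thus does not contradict the linear rates observed in [10] with a bisection line search and random initial data. Any proof of those rates on all polyhedral gauges must, however, use more than (1.2). For $u^2+|v|$ we prove only the rate $K^{-2}$, although we expect a linear one.

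Finally, we do not settle the general challenge of Lewis and Overton [10], which concerns almost sure convergence to stationarity on nonconvex functions. Our argument uses convexity, and it needs the ridges of $f$ to be straight in the direction of $z$. For a maximum of smooth functions with curved ridges, Euler's identity holds only up to an error, and that error is divided by $\sigma_k$ in the proof of Proposition 3.2. With a randomized line search, very small values of $\sigma_k$ should be rare. The probabilistic drift conditions used in [2] seem to be the natural tool for that case.
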